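# Khintchine's theorem for conformal fractals and for translates of absolutely friendly measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every absolutely friendly measure on $\mathbb R^d$ satisfies both halves of Khintchine's theorem after any translation outside a set of Hausdorff dimension zero. For Gibbs measures on nondegenerate conformal fractals no translation is needed, provided that in dimension one the system is affine or non-Möbius. This covers hyperbolic Julia sets and Schottky limit sets. We also obtain the Jarník–Besicovitch formula on these fractals near the Dirichlet exponent.

## 1. Introduction

For a positive non-increasing function $\psi$, let $W(\psi)$ be the set of $x\in\mathbb R^d$ such that $|x-p/q|_\infty\le\psi(q)$ for infinitely many $(p,q)\in\mathbb Z^d\times\mathbb N$. Write $W(v)$ when $\psi(q)=q^{-v}$. Call a probability measure $\mu$ *Khintchine* if, for every such $\psi$,
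$$\mu(W(\psi))=\begin{cases}0&\text{if }\sum_q(q\psi(q))^d<\infty,\\ 1&\text{otherwise.}\end{cases}$$

A compactly supported measure is *absolutely friendly* if it is doubling and, for some $\alpha>0$,
$$\mu(B(x,r)\cap L^{(\epsilon r)})\ll\epsilon^\alpha\mu(B(x,r))$$
for all hyperplanes $L$, all $x\in\operatorname{supp}\mu$, all $\epsilon>0$ and all small $r$. Here $L^{(\epsilon r)}$ is the $\epsilon r$-neighbourhood of $L$.

### Previous results

Following Weiss [W] and Kleinbock–Lindenstrauss–Weiss [KLW], Pollington and Velani [PV] proved that an absolutely friendly measure has $\mu(W(\psi))=0$ whenever $\sum q^{\alpha(d+1)/d-1}\psi(q)^\alpha<\infty$.

The full dichotomy is known for measures with an affine structure.

* After work of Yu [Y] and Khalil–Luethi [KL], Bénard, He and Zhang [BHZ1, BHZ2] proved that all irreducible self-similar measures are Khintchine.
* Shao [S] extended this to nondegenerate $C^{1+\alpha}$ images of self-similar measures.
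* Zhang [Z] proved effective equidistribution, with Khintchine-type consequences, for products of self-similar measures.

He and Liao [HL] computed $\dim_H(K\cap W(v))$, for $v$ near $1+1/d$, for strongly irreducible self-similar sets with the open set condition.

For general nonlinear conformal measures, the results I know are extremality [U, DFSU] and convergence statements of Pollington–Velani type [Ba].

### New results

Let $\mu_\theta$ be the translate of $\mu$ by $\theta\in\mathbb R^d$.

**Theorem A.** *For every absolutely friendly probability measure $\mu$ on $\mathbb R^d$, the set of $\theta$ for which $\mu_\theta$ is not Khintchine has Hausdorff dimension zero.*

No invariance of any kind is assumed, and the exceptional set does not depend on $\psi$. In particular $\mu*\nu$ is Khintchine whenever the probability measure $\nu$ vanishes on sets of dimension zero. Exceptions do occur. The Hausdorff measure on the numbers with partial quotients in $\{1,2\}$ is absolutely friendly and is supported on badly approximable numbers.

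A *conformal system* consists of:

* a finite strongly connected directed graph;
* a bounded connected open set $V_i\subset\mathbb R^d$ for each vertex $i$;
* for each edge $e$ from $i$ to $j$, an injective real-analytic conformal map $f_e$, defined near $\overline{V_j}$, with $f_e(\overline{V_j})\subset V_i$.

For a path $w=e_1\cdots e_n$, put $f_w=f_{e_1}\circ\dots\circ f_{e_n}$ and $r_w=\sup\|f_w'\|$. We require $r_w\ll2^{-cn}$ for some $c>0$. No separation condition is imposed. A graph with one vertex gives an iterated function system.

Let $\pi$ be the coding map on the space $\Sigma$ of infinite paths. Let $K=\pi(\Sigma)$, and let $K_i$ be the image of the paths starting at $i$. A *Gibbs measure* is $\mu=\pi_*\tilde\mu$, where $\tilde\mu$ is the equilibrium state of a Hölder potential. The system is *nondegenerate* if, for each $i$, no nonzero real-analytic function on $V_i$ vanishes on $K_i$. For $d=1$ this just means that $K$ is infinite.

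**Theorem B.** *Let $\mu$ be a Gibbs measure of a nondegenerate conformal system in $\mathbb R^d$. If $d=1$, assume either that all $f_e$ are affine, or that every vertex lies on a closed path $w$ for which $f_w$ is not a Möbius map. Then $\mu$ is Khintchine.*

For an iterated function system on the line, the second alternative says that at least one map is not Möbius. The continued fraction example shows that some such condition is necessary. We do not decide which non-affine Möbius systems on the line are exceptional.

**Theorem C.** *In Theorem B, suppose that some Gibbs measure is Ahlfors regular, as is the case under the open set condition. Then for all $v\ge1+1/d$ sufficiently close to $1+1/d$,*
$$\dim_H(K\cap W(v))=\dim_HK-d+\frac{d+1}{v}.$$

A degenerate system has a cylinder contained in an analytic hypersurface. Hence, through the usual Markov codings, Theorems B and C apply to the following.

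* The Julia set of any hyperbolic polynomial, unless it lies in a line or circle (see [EvS]). Both its normalized Hausdorff measure and its harmonic measure are Khintchine.
* Bounded limit sets of Zariski dense classical Schottky groups in $\mathbb R^d$, $d\ge2$, with their Patterson–Sullivan measures.

### Method

All three results follow from Theorem D below. It says that a random perturbation of small positive dimension makes any sufficiently non-concentrated measure equidistribute in the space of lattices.

The proof has three phases: initial dimension, dimension increment, and spectral gap. This scheme comes from [BFLM, LMW, BH1, BHZ1]. Multislicing, the use of submodularity, and the idea of an alternative between two dual projections are due to Bénard and He [BH1, BH2].

The new ingredients are an initial dimension estimate that needs no random walk, a short reduction of the increment to rank-one projections in every dimension, and the non-collision estimates of §6.

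## 2. Notation and quoted results

Logarithms are in base $2$. The letter $c$ denotes positive constants that may change from line to line.

Let $G=\mathrm{PGL}_{d+1}(\mathbb R)$, represented by matrices of determinant $\pm1$. Put $\Gamma=\mathrm{PGL}_{d+1}(\mathbb Z)$ and $D=\dim G=d(d+2)$. Then $X=G/\Gamma$ is the space of unimodular lattices, with Haar probability measure $m_X$. We give it the metric induced by a right-invariant Riemannian metric on $G$.

If $\operatorname{sys}z$ is the length of a shortest nonzero vector of $z$, the injectivity radius satisfies $\operatorname{inj}z\gg(\operatorname{sys}z)^{d+1}$.

The group $G$ acts projectively on $\mathbb R^d$ through $\hat x=(x,1)$. Let $n(u)$ be translation by $u$ and let $a_t$ be dilation by $2^t$. Put
$$\Lambda_t(x)=a_tn(-x)\Gamma=\{(2^{t/(d+1)}(p-qx),\,2^{-td/(d+1)}q):(p,q)\in\mathbb Z^{d+1}\}.$$
Let $\mathcal S$ and $\mathcal S_2$ be the $L^\infty$ and $L^2$ Sobolev norms on $X$ of a fixed large order $\ell$.

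We use three known theorems.

**Mixing** (see [KM]). If $m_X(\varphi)=0$, then
$$\Big|\int\varphi(gz)\chi(z)\,dm_X\Big|\ll\|g\|^{-c}\mathcal S_2(\varphi)\mathcal S_2(\chi).$$
We also use the estimate $m_X(\operatorname{sys}\le r)\asymp r^{d+1}$, $r\le1$, from [KM].

**Nondivergence** ([KLW]; [K, Theorem 2.2]). Let $\Omega$ be a compact Besicovitch metric space with a fully supported doubling probability measure. Let $h:\Omega\to\mathrm{SL}_{d+1}(\mathbb R)$ be continuous. Suppose that, for each nonzero subgroup $\Delta\le\mathbb Z^{d+1}$, the function $F=\operatorname{covol}(h(\cdot)\Delta)$ satisfies $\sup F\gg1$, and $\mathbb P(F<r\sup_BF\mid B)\ll r^\kappa$ on every ball $B$, uniformly in $\Delta$. Then $\mathbb P(\operatorname{sys}(h\mathbb Z^{d+1})<r)\ll r^\kappa$. The implied constant depends only on $d$ and the constants in the hypotheses.

**Bourgain's projection theorem** ([Bo]; [H, Theorem 1] in rank one). Write $N_\delta$ for covering numbers. Given $0<\alpha<D$ and $\kappa>0$, there is $\epsilon_0>0$ such that the following holds for small $\delta$. Suppose that $A\subset[0,1]^D$ and a random unit vector $\vartheta$ satisfy
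$$N_\delta(A)\ge\delta^{-\alpha+\epsilon_0},\qquad N_\delta(A\cap B(x,r))\le\delta^{-\epsilon_0}r^\kappa N_\delta(A),\qquad \mathbb P(|\vartheta\cdot v|\le r)\le\delta^{-\epsilon_0}r^\kappa$$
for all $x$, all unit vectors $v$ and all $r\ge\delta$. Then, with probability at least $1-\delta^{\epsilon_0}$, every $A'\subset A$ with $N_\delta(A')\ge\delta^{\epsilon_0}N_\delta(A)$ has $N_\delta(\vartheta\cdot A')\ge\delta^{-\alpha/D-\epsilon_0}$.

We also use the standard distortion and Gibbs properties of conformal systems (see [MU]).

**(G1)** For a path $w$ ending at $j$, we have $\|f_w'\|\asymp r_w$ on $V_j$ and $r_{we}\asymp r_w$. The normalized maps $r_w^{-1}(f_w-f_w(y))$, $y\in K_j$, extend holomorphically with uniform bounds to a fixed complex neighbourhood of $\overline{V_j}$.

**(G2)** We have $d\tilde\mu(v\omega)=J_v(\omega)\,d\tilde\mu(\omega)$, where $J_v\asymp\tilde\mu[v]$. If $\omega,\omega'$ share their first $n\ge1$ edges, then $J_v(\omega)/J_v(\omega')=1+O(2^{-cn})$.

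## 3. Diffuse random points and the equidistribution theorem

**Definition.** A random point $y$ of a compact set $K\subset\mathbb R^d$ is *diffuse* if there are finite partitions $\mathcal C_t$, $t=0,1,\dots$, of the probability space, and points $y_C\in K$ for $C\in\mathcal C_t$, with two properties. First, the vector $u=2^t(y-y_C)$ is bounded on $C$. Second, for nonzero polynomials $Q$ of degree at most $k$,
$$\mathbb P(|Q(u)|\le r\|Q\|\mid C)\ll_k r^{\kappa_k},\qquad\kappa_k>0.\tag{1}$$
Both bounds are uniform in $t$ and $C$.

By Fubini's theorem, (1) extends to polynomials in boundedly many independent copies of $u$, with smaller exponents.

**Lemma 1.** *A point with absolutely friendly law $\mu$ is diffuse.*

*Proof.* Take the Voronoi cells of a maximal $2^{-t}$-separated subset of $\operatorname{supp}\mu$. We induct on the degree of $Q$, with $\|Q\|=1$.

If all coefficients of $\nabla Q$ are below a small constant, then $|Q(u)|\gg1$. Otherwise, the inductive hypothesis bounds the probability that $|\nabla Q(u)|\le r^{1/4}$.

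Cover the remaining part of $\{|Q|\le r\}$ in the rescaled cell by boundedly overlapping balls of radius $r^{1/2}$ centred in that part. By Taylor's formula, in each ball it lies within $O(r^{3/4})$ of a hyperplane. Absolute decay and doubling bound its conditional probability by $O(r^{\alpha/4})$. ∎

**Lemma 2.** *Consider a nondegenerate conformal system, and let $B_w$ be a ball of radius $r_w$ centred in $\pi[w]$. For nonzero $Q$ of degree at most $k$,*
$$\tilde\mu\big(|Q\circ\pi|\le r\sup\nolimits_{B_w}|Q|\ \big|\ [w]\big)\ll_k r^{\kappa_k}.$$
*Consequently $\pi(\omega)$, conditioned on its initial vertex, is diffuse. The partitions $\mathcal C_t$ are nested, and are given by the shortest prefixes $w$ with $r_w\le2^{-t}$.*

*Proof.* By (G1), every limit $\phi$ of normalized maps is an analytic local diffeomorphism on some $V_j$. So $Q\circ\phi$ does not vanish identically on $K_j$.

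By compactness there is $n_0$ such that, for all $w$ and $Q$, some extension of $w$ by $n_0$ edges has $|Q\circ\pi|\gg\sup_{B_w}|Q|$ on its cylinder. By (G2), this extension has conditional probability at least $c$.

The probability of missing such an extension in $n$ successive blocks is at most $(1-c)^n$. During these blocks, the supremum of $|Q|$ on the corresponding ball decreases by a factor at most $2^{O_k(n)}$. The estimate follows. ∎

In particular, a Gibbs measure satisfies
$$\mu(|Q|\le r\|Q\|)\ll_k r^{\kappa_k},\qquad \mu(B(x,r))\ll r^c.\tag{2}$$

**Lemma 3.** *If $\mu$ is such a Gibbs measure, then $\mu(\operatorname{inj}\Lambda_t\le r)\ll r^c$ uniformly in $t\ge0$. The same holds for $\mu_\theta$ when $\mu$ is absolutely friendly and $\theta$ ranges over a bounded set.*

*Proof.* Apply nondivergence on the ultrametric space $\Sigma$, or on $\operatorname{supp}\mu$. The coordinates of $a_tn(-x)\mathbf w$, for $\mathbf w\in\bigwedge^j\mathbb Z^{d+1}$, are affine in $x$. The condition on balls therefore follows from Lemma 2 or from absolute decay.

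For $j\le d$, write $\mathbf w=\mathbf w_0+\mathbf w_1\wedge e_{d+1}\neq0$. The component $\mathbf w_0-\mathbf w_1\wedge x$ of $n(-x)\mathbf w$ is expanded by $a_t$, and it is a nonzero affine function with integer coefficients. Its supremum is $\gg1$, because the support lies in no hyperplane. For $j=d+1$ the covolume is at least $1$. ∎

For a local diffeomorphism $f$, let $A(f,y)\in G$ be the affine map $w\mapsto f(y)+f'(y)w$. Put
$$z_t=z_t(f,y)=a_tA(f,y)^{-1}\Gamma.$$
Write $[b,M,\xi]$ for the projective map $w\mapsto b+Mw/(1+\xi\cdot w)$. These are smooth coordinates near the identity, and
$$a_s[b,M,\xi]a_{-s}=[2^sb,M,2^{-s}\xi].$$

**Theorem D.** *Let $y$ be a diffuse random point of $K$. For each large integer $T$, let $f=f^{(T)}$ be a random map independent of $y$, and let $\tilde f$ be a further independent copy. Assume the following, with $r_0,\kappa>0$ and all implied constants independent of $T$.*

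**(H1)** *The maps $u\mapsto f'(x)^{-1}(f(x+u)-f(x))$, for $x\in K$, are defined and bounded in $C^2$ on $|u|<r_0$.*

**(H2)** *$\mathbb P(\operatorname{inj}z_t\le r)\ll Tr^\kappa$ for $0\le t\le T$.*

**(H3)** *With probability $1-O(2^{-\kappa T})$, there is no $\gamma\in\Gamma$ with*
$$A(\tilde f,y)^{-1}\gamma A(f,y)=[b,M,\xi],\qquad|b|\le2^{-T/4},\quad\|M-I\|\le\tfrac12,\quad|\xi|\le2^{\kappa T}.\tag{3}$$

*Then there are $L,c>0$ such that, for large $T$, integers $L\sqrt T\le\tau\le T/L$ and $T/2\le t\le T$, and smooth $\varphi$ with $m_X(\varphi)=0$,*
$$\mathbb E\,\big|\mathbb E[\varphi(z_t)\mid f,\mathcal C_{t-\tau}]\big|\le\mathcal S(\varphi)2^{-c\tau}.$$

We call (3) a *collision*. We will use (H1) through the following consequence of Taylor's formula, valid for $x\in K$, bounded $u$ and large $s$:
$$a_sA(f,x)^{-1}A(f,x+2^{-s}u)a_{-s}=n(u)+O(2^{-s}).\tag{4}$$

## 4. A projection lemma

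For a discrete random variable $U$, let $I(U)$ be minus the logarithm of the probability of the value taken by $U$. Thus $I(U)$ is itself a random variable, and $I(U)\le I(U,V)$. We need two facts.

**(I1)** If, on an event $E$, each value of $U$ is compatible with at most $M$ values of $V$, then
$$\mathbb P\big(E,\ I(U,V)>I(U)+\log M+x\big)\le2^{-x}.$$

**(I2)** We have
$$\mathbb P\big(I(U,V,W)+I(W)>I(U,W)+I(V,W)+x\big)\le2^{-x}.$$

For (I1), sum the masses of the offending atoms. For (I2), apply Markov's inequality to
$$\mathbb E\,2^{I(U,V,W)+I(W)-I(U,W)-I(V,W)}\le\sum_{u,v,w}\frac{p(u,w)p(v,w)}{p(w)}=1.$$

Let $\tau$ be a large integer. An event is *negligible* if its probability is $O(2^{-c\tau})$, uniformly in the other parameters. Write $A\gtrsim B$ if $\{A<B-\epsilon\tau\}$ is negligible for each fixed $\epsilon>0$. Write $A\approx B$ if also $B\gtrsim A$. We say that such a relation holds *on $E$* if it holds after intersecting the exceptional events with $E$.

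**(I3)** Suppose that $A_1,\dots,A_k$ are i.i.d. conditionally on data that determine $B$ and $E$. If $\sum A_i\gtrsim kB$ on $E$, then $A_1\gtrsim B$ on $E$.

Indeed, by Jensen's inequality, $\mathbb P(E,A_1<B-\epsilon\tau)^k\le\mathbb P(E,\text{ all }A_i<B-\epsilon\tau)$.

Identify $\mathfrak g=\mathfrak{sl}_{d+1}$ with $\mathbb R^D$, and also with the space of projective vector fields on $\mathbb R^d$. Put $P_uZ=Z(u)$ and $N_uZ=(Z(u),Z'(u))$. Their kernels are
$$\mathfrak p_u=\{Z:Z\hat u\in\mathbb R\hat u\},\qquad\mathfrak n_u=\{\hat u\xi^{\mathsf T}:\xi\cdot\hat u=0\}.$$
These are annihilators of each other under the trace form, and $\dim\mathfrak n_u=d$. Write $[\,\cdot\,]_j$ for the dyadic cube of side $2^{-j}$ containing a vector.

Let $Z$ have an arbitrary law on $[0,1)^D$. Let $u=u_1,u_2,\dots,u_{d+2}$ be i.i.d., bounded, independent of $Z$, and satisfy (1). Information is computed with the $u_i$ held fixed. Put
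$$h=I([Z]_\tau),\qquad H(\mathfrak p_u)=I([P_uZ]_\tau),\qquad H(\mathfrak n_u)=I([N_uZ]_\tau).$$
Define the *excess*
$$\mathcal E(V)=H(V)-\frac{\operatorname{codim}V}{D}\,h.$$

**Lemma 4.** *Uniformly in the law of $Z$, we have $\mathcal E(\mathfrak p_u)\gtrsim0$ and $\mathcal E(\mathfrak n_u)\gtrsim0$. Moreover, for each $0<\alpha<D$ there is $\epsilon_1>0$ such that*
$$\mathcal E(\mathfrak p_u)+\mathcal E(\mathfrak n_u)\gtrsim\epsilon_1\tau/d$$
*on the event*
$$E=\{I([Z]_j)\ge\alpha j-\epsilon_1\tau\text{ for }0\le j\le\tau,\quad h\le(\alpha+\epsilon_1)\tau\}.$$

*Proof.* **Submodularity.** We do linear algebra over the field of rational functions in the $u_i$. Every subspace $V$ is the kernel of a polynomial matrix $L$. Set $H(V)=I([LZ]_\tau)$.

If $\ker L\subset\ker L'$, then $qL'=ML$ for a nonzero polynomial $q$ and a polynomial matrix $M$. By (1), $|q|\ge2^{-\epsilon\tau}$ outside a negligible event. So (I1) gives $I([L'Z]_\tau)\lesssim I([LZ]_\tau)$. Hence $H(V)$ is well defined up to $\approx$.

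Apply (I2) to matrices with kernels $V$, $V'$ and $V+V'$. This gives
$$\mathcal E(V\cap V')+\mathcal E(V+V')\lesssim\mathcal E(V)+\mathcal E(V'),\qquad\mathcal E(0)=\mathcal E(\mathfrak g)=0.\tag{5}$$

**Nonnegativity.** A matrix with $d+2$ eigenvectors in general position is scalar. Hence $\bigcap_i\mathfrak p_{u_i}=0$, and dually $\mathfrak g=\bigoplus_i\mathfrak n_{u_i}$. Iterating (5) gives $\sum_i\mathcal E(\mathfrak p_{u_i})\gtrsim0$ and $\sum_i\mathcal E(\mathfrak n_{u_i})\gtrsim0$. The first assertion follows from (I3).

The spaces $\mathfrak n_{u_1}\cap\mathfrak p_{u_j}$, $2\le j\le d+1$, are $d$ independent hyperplanes of $\mathfrak n_{u_1}$. By (5), their excesses sum to $\gtrsim(d-1)\mathcal E(\mathfrak n_{u_1})\gtrsim0$. Applying (I3) conditionally on $(Z,u_1)$, and using symmetry, we get
$$\mathcal E(\mathfrak n_{u_i}\cap\mathfrak p_{u_j})\gtrsim0\qquad(i\ne j).\tag{6}$$

**Reduction to rank one.** For $k\le d$, let
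$$W_k=\mathfrak p_{u_1}+\mathfrak n_{u_2}+\dots+\mathfrak n_{u_k}=\{Z:Z\hat u_1\in\operatorname{span}(\hat u_1,\dots,\hat u_k)\}.$$
Then $W_{k-1}\cap\mathfrak n_{u_k}=\mathfrak p_{u_1}\cap\mathfrak n_{u_k}$. By (5) and (6),
$$\mathcal E(W_d)\lesssim\mathcal E(\mathfrak p_{u_1})+\sum_{k=2}^d\mathcal E(\mathfrak n_{u_k})\lesssim\sum_{k=1}^d\big(\mathcal E(\mathfrak p_{u_k})+\mathcal E(\mathfrak n_{u_k})\big).$$
By (I3), it remains to show that $\mathcal E(W_d)\gtrsim\epsilon_1\tau$ on $E$.

**The rank-one estimate.** The space $W_d$ is the kernel of the functional
$$l(Z)=\det(Z\hat u_1,\hat u_1,\dots,\hat u_d).$$
For each unit $Y\in\mathfrak g$, $l(Y)$ is a nonzero polynomial in the $u_i$, of norm $\gg1$. By (1), the direction of $l$ satisfies the hypothesis of Bourgain's theorem for some $\kappa\le\alpha$. Let $\epsilon_0$ be given by that theorem, and put $\epsilon_1=\epsilon_0/10$ and $\delta=2^{-\tau}$.

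Regard $E$ as a union of dyadic $\delta$-cubes. Each has mass between $\delta^{\alpha+\epsilon_1}$ and $\delta^{\alpha-\epsilon_1}$. We may assume $\mathbb P(E)\ge\delta^{\epsilon_1}$. Then
$$N_\delta(E)\gg\delta^{-\alpha+2\epsilon_1},\qquad N_\delta(E\cap B(x,r))\ll r^\alpha\delta^{-\alpha-2\epsilon_1}\ll\delta^{-4\epsilon_1}r^\alpha N_\delta(E).$$
So, outside a negligible event, the conclusion of Bourgain's theorem holds for $E$, and also $\|l\|\ge\delta^{\epsilon_1}$.

Let $E'\subset E$ be the set where $H(W_d)\le(\alpha/D+3\epsilon_1)\tau$. Its projection in the direction of $l$ has covering number $O(\delta^{-\alpha/D-4\epsilon_1})$. Therefore $N_\delta(E')<\delta^{\epsilon_0}N_\delta(E)$, and $E'$ has mass $O(\delta^{\epsilon_0-2\epsilon_1})$. On $E\setminus E'$ we have $\mathcal E(W_d)\ge\epsilon_1\tau$. ∎

## 5. Proof of Theorem D

All times and logarithmic scales in this section are integers. Let $\mathcal D_\sigma$ be the Voronoi partition of a maximal $2^{-\sigma}$-separated subset of $X$. A ball of radius $O(2^{-\sigma})$ meets $O(1)$ of its cells.

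Let $I_t(\sigma)$ be the information of the cell $\mathcal D_\sigma(z_t(f,y))$, computed for the law of $f$ with $y$ held fixed. We say that $\mathcal P(\beta)$ holds if there are $L,c>0$ such that, for large $T$,
$$\mathbb P(I_t(\sigma)<\beta\sigma)\le2^{-c\sigma}\quad\text{whenever }L\sqrt T\le\sigma\le T/L,\quad T/4+L\sigma\le t\le T.$$

### Step 1. $\mathcal P(\beta)$ holds for some $\beta>0$

Let $T/4\le t\le T$, and let $\rho\ge2^{-\kappa T}$ be small. We claim that
$$\mathbb P\big(\operatorname{dist}(z_t(f,y),z_t(\tilde f,y))\le\rho\big)\ll T^2\rho^c.\tag{7}$$
This gives $\mathbb E\,2^{-I_t(\sigma)}\ll T^22^{-c\sigma}$, and Markov's inequality then completes the step.

Put $g_\gamma(y)=A(\tilde f,y)^{-1}\gamma A(f,y)$. On the event in (7) there is $\gamma\in\Gamma$ with
$$g_\gamma(y)=[b,M,\xi],\qquad|b|\ll\rho2^{-t},\quad\|M-I\|\ll\rho,\quad|\xi|\ll\rho2^t.$$
If $|\xi|\le1/\rho$, this is a collision, and (H3) applies.

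Otherwise, choose $s$ with $\rho^{1/2}\le2^{-s}|\xi|<2\rho^{1/2}$. Then $2^{-s}\le\rho$ and $s\le t$. Moreover,
$$h:=a_sg_\gamma(y)a_{-s}=[O(\rho),I+O(\rho),\zeta],\qquad|\zeta|\asymp\rho^{1/2}.\tag{8}$$
By (H2), after discarding probability $O(T^2\rho^{\kappa/3})$, we may assume that $\operatorname{inj}z_s(f,y)\ge\rho^{1/3}$.

Fix $f,\tilde f,s$ and an atom of $\mathcal C_s$. Suppose that two values $y$ and $y_1=y+2^{-s}u$ arising from this atom have these properties, with elements $\gamma$ and $\gamma_1$. By (4),
$$a_sg_\gamma(y_1)a_{-s}=n(-u)hn(u)+O(\rho).$$
This element is $O(\rho^{1/2})$-close to the identity, and it carries $z_s(f,y_1)$ to $z_s(\tilde f,y_1)$. The same is true of $a_sg_{\gamma_1}(y_1)a_{-s}$. By the bound on the injectivity radius, the two elements are equal.

Comparing their Jacobian determinants at $0$, using (8) at both points, gives
$$(1+\zeta\cdot u)^{-d-1}=1+O(\rho).$$
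Thus $|\zeta\cdot u|\ll\rho$, so $u$ lies within $O(\rho^{1/2})$ of a hyperplane. Keep $y$ fixed and let $y_1$ vary. By (1), the event has conditional probability $O(\rho^c)$ in the atom. Summing over $s$ proves (7).

### Step 2. An evolution inequality

Let $\tau\ge\sqrt T$ and $20\tau\le t\le T$. Condition on $C\in\mathcal C_t$. Then $z=z_t(f,y_C)$ and $u=2^t(y-y_C)$ are independent. By (4), up to distance $O(2^{\tau-t})$,
$$z_t=n(-u)z,\qquad z_{t+\tau}=a_\tau n(-u)z.\tag{9}$$
By (H2), $\operatorname{inj}z\ge2^{-\tau}$ outside a negligible event.

Let $R=\mathcal D_{7\tau}(z)$, with centre $z_R$. Write $z=\exp(Z)z_R$ with $|Z|\ll2^{-7\tau}$, and put $Y_\sigma=(R,[Z]_\sigma)$. By (I1),
$$I_t(\sigma)\approx I(Y_\sigma)\qquad(8\tau\le\sigma\le12\tau).$$
Conditionally on $Y_\sigma$, rescale the cube $[Z]_\sigma$ to $[0,1)^D$. Write $H^\sigma,\mathcal E^\sigma,h^\sigma$ for the quantities of §4 attached to the resulting law. Then $h^\sigma=I(Y_{\sigma+\tau})-I(Y_\sigma)$.

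Let $\sigma\in\{9\tau,10\tau,11\tau\}$, and fix $u$. Suppose that two values $z,z^*$ give the same cell $\mathcal D_\sigma(z_{t+\tau})$. Then $z^*=\exp(\Xi)z$ with $|\operatorname{Ad}(a_\tau n(-u))\Xi|\ll2^{-\sigma}$.

The map $\operatorname{Ad}(a_\tau)$ multiplies the constant, linear and quadratic parts of a vector field by $2^\tau$, $1$ and $2^{-\tau}$. Hence
$$|\Xi|\ll2^{\tau-\sigma},\qquad|N_u\Xi|\ll2^{-\sigma},\qquad|P_u\Xi|\ll2^{-\sigma-\tau}.$$
Only $O(1)$ cells $R$ can therefore occur. Within one of them, injectivity gives $Z^*-Z=\Xi+O(2^{-14\tau})$. By (I1),
$$I_{t+\tau}(\sigma)\gtrsim I(Y_{\sigma-\tau},[N_uZ]_\sigma,[P_uZ]_{\sigma+\tau}).$$

Apply (I2) with $U=Y_\sigma$, $V=[P_uZ]_{\sigma+\tau}$ and $W=(Y_{\sigma-\tau},[N_uZ]_\sigma)$. Since $I(U,W)\approx I(U)$, we obtain
$$I_{t+\tau}(\sigma)\gtrsim I(W)+I(U,V)-I(U)\approx I_t(\sigma-\tau)+H^{\sigma-\tau}(\mathfrak n_u)+H^\sigma(\mathfrak p_u).$$
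With $\lambda=d/D=1/(d+2)\le1/3$, this reads
$$I_{t+\tau}(\sigma)\gtrsim\lambda I_t(\sigma-\tau)+(1-2\lambda)I_t(\sigma)+\lambda I_t(\sigma+\tau)+\mathcal E^{\sigma-\tau}(\mathfrak n_u)+\mathcal E^\sigma(\mathfrak p_u).\tag{10}$$
Lemma 4 is uniform in the conditional laws, so it applies to the last two terms.

### Step 3. $\mathcal P(\beta)$ holds for every $\beta<D$

Suppose that $\alpha=\sup\{\beta:\mathcal P(\beta)\}<D$. By Step 1, $\alpha>0$. Take $\epsilon_1$ from Lemma 4, and choose $\beta\in(\alpha-\lambda^2\epsilon_1/100,\alpha)$. Put $F_t(\sigma)=I_t(\sigma)-\beta\sigma$.

For $t,\tau$ in the ranges allowed by $\mathcal P(\beta)$, a union bound gives $F_t(\sigma)\gtrsim0$ simultaneously for $8\tau\le\sigma\le12\tau$. By (10), $F_{t+\tau}(\sigma)\gtrsim0$ for $\sigma=9\tau,10\tau,11\tau$. It also gives
$$F_{t+\tau}(10\tau)+F_{t+\tau}(11\tau)\gtrsim\lambda\big(F_t(10\tau)+F_t(11\tau)\big)+\mathcal E^{10\tau}(\mathfrak p_u)+\mathcal E^{10\tau}(\mathfrak n_u).\tag{11}$$

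We claim that the right side of (11) is $\gtrsim\lambda\epsilon_1\tau/4$. This is clear where $F_t(10\tau)+F_t(11\tau)\ge\epsilon_1\tau/4$. On the complementary event,
$$I(Y_{10\tau+j})-I(Y_{10\tau})\gtrsim\beta j-\epsilon_1\tau/4\quad(0\le j\le\tau),\qquad h^{10\tau}\lesssim(\beta+\epsilon_1/4)\tau.$$
So the event $E$ of Lemma 4 holds there, apart from a negligible set, and that lemma proves the claim.

Now apply (10) at time $t+\tau$, dropping the excess terms. We get
$$F_{t+2\tau}(10\tau)\gtrsim\lambda^2\epsilon_1\tau/4.$$
Changing $\sigma$ by at most $10$ does not affect $I_t(\sigma)$ up to $\approx$. Thus $\mathcal P(\beta+\lambda^2\epsilon_1/50)$ holds, with a larger $L$. This contradicts the definition of $\alpha$.

### Step 4. Equidistribution

Normalize $\mathcal S(\varphi)=1$. Condition on $C\in\mathcal C_{t-\tau}$, and define $z,u$ as in Step 2 at time $t-\tau$. By (9),
$$\mathbb E[\varphi(z_t)\mid f,C]=\Phi(z)+O(2^{2\tau-t}),\qquad\Phi(z)=\mathbb E_u\,\varphi(a_\tau n(-u)z).$$
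The function $\Phi$ is $O(2^\tau)$-Lipschitz. By mixing and (1), there is a fixed $0<\eta<1/2$ such that
$$\|\Phi\|_2^2\ll\mathbb E(1+2^\tau|u_1-u_2|)^{-c}\ll2^{-4\eta\tau}.$$

Call a cell of $\mathcal D_{2\tau}$ *bad* if it contains a point with $\operatorname{inj}\ge2^{-\tau}$ and $|\Phi|\ge2^{-\eta\tau}$. A bad cell has volume $\gg2^{-2D\tau}$, and $|\Phi|\gg2^{-\eta\tau}$ throughout it. So there are $O(2^{(2D-2\eta)\tau})$ bad cells.

By $\mathcal P(D-\eta/4)$ and (I1), outside a negligible event the cell containing $z$ has probability at most $2^{-(2D-\eta)\tau}$. Hence the event that $z$ lies in a bad cell is negligible. Together with (H2), this proves Theorem D. ∎

## 6. Translates and conformal systems

**Proposition 5.** *Let $\mu$ be as in Theorem B. There are $L,c>0$ such that*
$$\Big|\int b(x)\varphi(\Lambda_T(x))\,d\mu(x)\Big|\ll\mathcal S(\varphi)2^{-c\tau}\tag{12}$$
*whenever $L\sqrt T\le\tau\le T/L$ are integers, $m_X(\varphi)=0$, $|b|\le1$ and $\operatorname{Lip}b\le2^{T-2\tau}$.*

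*Suppose instead that $\mu$ is absolutely friendly. Let $\theta$ have a compactly supported law $\nu$ with $\nu(B(x,r))\ll r^\beta$ for some $\beta>0$. Then the expectation over $\theta$ of the left side of (12), with $\mu_\theta$ in place of $\mu$, satisfies the same bound.*

Taking $b=1$ gives equidistribution of $\Lambda_T$ at an exponential rate.

### 6.1 Translates

Let $y$ have law $\mu$, and let $f(y)=y+\theta$. Then $z_t=\Lambda_t(y+\theta)$. Hypothesis (H1) is trivial, and (H2) is Lemma 3.

A collision forces $\|\gamma\|\ll2^{\kappa T}$ and $|\gamma(y+\theta)-y-\tilde\theta|\le2^{-T/4}$. Summing over $\gamma$, its probability is $O(2^{\kappa(d+1)^2T-\beta T/4})$. So (H3) holds for small $\kappa$.

Finally, $b(y+\theta)$ varies by $O(2^{-\tau})$ on each atom of $\mathcal C_{T-\tau}$. Theorem D gives the assertion.

### 6.2 Conformal systems: reduction to (H3)

Fix a small $\epsilon>0$ and put $m=\lfloor\epsilon T\rfloor$. Constants in expressions $2^{O(m)}$ will not depend on $\epsilon$.

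Fix a vertex $i$. Choose a path $v$ of length $m$ ending at $i$, with probability proportional to $\tilde\mu[v]$. Independently, choose $\omega$ according to $\tilde\mu$ conditioned to start at $i$. Put
$$f=f_v,\qquad y=\pi(\omega),\qquad x=f(y).$$
By (G2), $\mu$ is the sum over $i$ of the laws of $x$, weighted by densities $p(v,\omega)\asymp1$. For $t\ge T/4$, these densities vary by $O(2^{-cT})$ on atoms of $\mathcal C_t$. In particular, the law of $x$ is at most a constant times $\mu$.

Hypothesis (H1) follows from (G1). Write $f'(y)=2^{-j}R$, with $R$ conformal, $1\le\|R\|<2$, and $j$ an integer with $0\le j\ll m$. Then
$$\Lambda_{t+j}(x)=Rz_t.\tag{13}$$
Lemma 3 and a union bound over $j$ give (H2). We verify (H3) in §6.3, and first deduce (12) from it.

Let $\delta\ge2^{-T/4}$, and fix a $\delta$-net of the possible matrices $R$. By (G1), we can choose $j\le T/2$ and $R$ in the net, depending only on $f$ and the atom of $\mathcal C_{\lfloor T/4\rfloor}$, so that $2^jf'(y)=R+O(\delta)$. Then $\Lambda_T(x)$ is within $O(\delta)$ of $Rz_{T-j}$.

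For each of the $O(T\delta^{-d^2})$ pairs $(j,R)$, the event that it is chosen is determined by $f$ and $\mathcal C_{T-j-\tau}$. On each atom in this event, $x$ varies by $O(2^{\tau-T})$, so $b(x)p(v,\omega)$ varies by $O(2^{-c\tau})$.

Apply Theorem D to $\varphi(R\,\cdot)$ at time $T-j$, and sum over $i$ and the pairs. The left side of (12) is
$$\ll\mathcal S(\varphi)\big(\delta+T\delta^{-d^2}2^{-c\tau}\big).$$
Taking $\delta$ to be a small power of $2^{-\tau}$ proves (12).

### 6.3 Conformal systems: collisions are rare

Take $\kappa\le\epsilon$. It suffices to bound the probability of a collision by $O(2^{-cm})$, since we may then decrease $\kappa$. A collision forces $\|\gamma\|\le2^{O(m)}$, so only $2^{O(m)}$ elements $\gamma$ are relevant.

**(a) Any single $\gamma$ is unlikely.** Given $\gamma,f,y$, a collision confines $\tilde f(y)$ to a ball of radius $2^{-T/4}$. It therefore confines $\pi[\tilde v]$ to a ball of radius $O(2^{-cm})$. By (2), this has probability $O(2^{-c_0m})$ for a fixed $c_0>0$.

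**(b) A collision usually forces contact of order four.** Put $F=\gamma\circ f-\tilde f$ and $\delta_k=2^{-T/4^{k+1}}$. At a collision point $y$ we have $|F(y)|\le\delta_0$. By (3) and (G1), the derivatives of $F$ up to order five are bounded by $2^{O(m)}$ on $B(y,2^{-2m})$.

Fix $f,\tilde f,\gamma$, and a partial derivative $\Psi$ of order $k\le3$ of a component of $F$. Consider collision points with
$$|\Psi(y)|\le\delta_k,\qquad|\nabla\Psi(y)|>\delta_{k+1}=\delta_k^{1/4}.$$
Let $y,y_1$ be two such points from one atom of $\mathcal C_s$, where $2^{-s}\asymp\delta_k^{1/2}$. Taylor's formula gives $|\nabla\Psi(y)\cdot(y_1-y)|\le2^{O(m)}\delta_k$. For small $\epsilon$, this puts $y_1$ within $\delta_k^{5/8}$ of a hyperplane. By (1), these points have probability $O(\delta_k^{\kappa_1/8})$.

For small $\epsilon$ we can sum this bound over $\gamma$. We may therefore assume that all derivatives of $F$ of order at most four are bounded by $\delta_4$ at $y$.

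Call a quantity *tiny* if it is bounded by $2^{O(m)}\delta_4$. For small $\epsilon$, the tiny quantities below are at most $2^{-T/2000}$. Write
$$\gamma(w)=\frac{Bw+b_0}{\zeta\cdot w+e_0},$$
with integer coefficients and determinant $\pm1$.

**(c) The case $d\ge2$.** The matrix $\gamma'(x)$ differs by a tiny amount from the conformal matrix $\tilde f'(y)f'(y)^{-1}$. Put
$$N(w)=(\zeta\cdot w+e_0)B-(Bw+b_0)\zeta^{\mathsf T}=(\zeta\cdot w+e_0)^2\gamma'(w),$$
$$Q_\gamma=d\,N^{\mathsf T}N-\operatorname{tr}(N^{\mathsf T}N)I.$$
Then $Q_\gamma(x)$ is tiny. The entries of $Q_\gamma$ are integer polynomials of degree at most two. By (2), all $\gamma$ with $Q_\gamma\not\equiv0$ together contribute probability $2^{O(m)-cT}$, with $c$ independent of $\epsilon$.

If $\zeta\ne0$, then $N$ has rank one on the hyperplane $\zeta\cdot w+e_0=0$, so $Q_\gamma\not\equiv0$. Thus $Q_\gamma\equiv0$ forces $\zeta=0$, $e_0=\pm1$ and $B\in O(d)\cap\mathrm{GL}_d(\mathbb Z)$. Since $x$ and $\gamma(x)$ are bounded, only boundedly many $\gamma$ remain. Now (a) finishes this case.

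**(d) The affine case with $d=1$.** Here $\gamma''(x)=\mp2\zeta(\zeta x+e_0)^{-3}$ is tiny, so the integer $\zeta$ is zero. Again only boundedly many $\gamma$ remain, and (a) applies.

**(e) The non-Möbius case with $d=1$.** Let $Sf$ denote the Schwarzian derivative. It vanishes identically exactly for Möbius maps, and
$$S(f\circ g)=(Sf\circ g)(g')^2+Sg.\tag{14}$$
By (b), the function $Sf-S\tilde f$ and its derivative are tiny at $y$.

Let $\eta$ be a left-infinite path ending at $j$. By (14) and (G1), the functions $Sf_w$, for terminal segments $w$ of $\eta$, converge to an analytic function $S_\eta$ on $V_j$. Prolonging $w$ to the left changes $Sf_w$ by $O(r_w^2)$. There are two cases.

*Case 1: for every $j$ and every $y\in K_j$, the values $S_\eta(y)$ are not all equal.*

By compactness there are $n_0$ and $c$ with the following property. For every $y\in K_j$ there are paths $w_1,w_2$ of length $n_0$ ending at $j$ such that
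$$|Sf_{v_1w_1}(y)-Sf_{v_2w_2}(y)|\ge c$$
for all admissible, possibly empty, paths $v_1,v_2$.

Fix $y$ and $\tilde f$, and reveal $v$ from its end in blocks of length $n_0$. If $w$ is the segment revealed so far, apply this property at $f_w(y)$. By (14), two choices of the next block give values of $Sf(y)$ at least $c|f_w'(y)|^2\ge2^{-O(m)}$ apart, whatever the remaining edges are.

At least one of these choices prevents $Sf(y)-S\tilde f(y)$ from being tiny. By (G2), each choice has conditional probability $\gg1$. The probability that the difference is tiny is therefore $O(2^{-cm})$.

*Case 2: for some $j$ and some $y_0\in K_j$, all the values $S_\eta(y_0)$ agree.*

Let $\eta,\eta'$ end at a vertex $a$. By (14), $S_\eta=S_{\eta'}$ at $f_w(y_0)$ for every path $w$ from $a$ to $j$. These points are dense in $K_a$. By nondegeneracy, $S_\eta$ is a function $q_a$ depending only on $a$. For every path $w$ from $a$ to $a'$,
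$$Sf_w=q_{a'}-(q_a\circ f_w)(f_w')^2.$$
No $q_a$ vanishes identically, since otherwise every closed path at $a$ would give a Möbius map.

Let $a,\tilde a$ be the initial vertices of $v,\tilde v$. These paths end at the same vertex, so
$$(q_{\tilde a}\circ\tilde f)(\tilde f')^2-(q_a\circ f)(f')^2$$
and its derivative are tiny at $y$. By (b), we may replace $\tilde f$ by $\gamma\circ f$. Hence
$$(q_{\tilde a}\circ\gamma)(\gamma')^2-q_a\quad\text{and its derivative are tiny at }x.\tag{15}$$

Put $M_0=2^{c_0m/32}$. Each $q_a$ has finitely many zeros near $K_a$, all of finite order. So by (2), outside probability $O(2^{-cm})$, both $|q_a(x)|$ and $|q_{\tilde a}(\gamma x)|$ are at least $1/M_0$.

Then (15) gives $|\gamma'(x)|^{\pm2}\ll M_0$ and $|\gamma''(x)|\ll M_0^3$. We have
$$|\gamma'(x)|=|\zeta x+e_0|^{-2},\qquad|\gamma''(x)|=2|\zeta||\zeta x+e_0|^{-3},\qquad B=\gamma'(x)(\zeta x+e_0)+\zeta\gamma(x).$$
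Since $x$ and $\gamma(x)$ are bounded, it follows that $\|\gamma\|\ll M_0^4$. There are $O(M_0^{16})=O(2^{c_0m/2})$ such elements, and (a) finishes this case.

This proves (H3), and with it Proposition 5. ∎

## 7. Proofs of Theorems A and B

### Test functions

For $k\ge0$, let $B_k$ be the set of lattices containing a vector $(v',v_{d+1})$ with
$$|v'|_\infty\le v_{d+1},\qquad0<v_{d+1}\le2^{-k}.$$
Define $B_k'$ in the same way, with $|v'|_\infty\le2v_{d+1}$ and $0<v_{d+1}\le2^{1-k}$. Then
$$\Lambda_t(x)\in B_k\iff|x-p/q|_\infty\le2^{-t}\text{ for some }p\text{ and some }1\le q\le2^{td/(d+1)-k}.\tag{16}$$
For $B_k'$, both bounds are doubled. Finitely many rotations of the defining cone cover a ball of comparable size, so
$$m_X(B_k)\asymp m_X(B_k')\asymp2^{-(d+1)k}.$$

Convolve the indicator of a small fixed thickening of $B_k$ with a fixed bump function on $G$. This gives smooth functions with $1_{B_k}\le\varphi_k\le1_{B_k'}$. Writing $\varphi_k^\circ=\varphi_k-m_X(\varphi_k)$, we have
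$$\mathcal S(\varphi_k)\ll1,\qquad\mathcal S_2(\varphi_k^\circ)^2\ll m_X(\varphi_k).$$

Let $\Delta_t(\mu)$ be the maximum of
$$\Big|\int\varphi_k^\circ(\Lambda_t)\chi(\Lambda_s)\,d\mu-\int\varphi_k^\circ(a_{t-s}z)\chi(z)\,dm_X\Big|\tag{17}$$
over integers $0\le s,j,k\le t$ and $\chi\in\{1,\varphi_j^\circ\}$.

**Lemma 6.** *If $\sum_tt\,\Delta_t(\mu)<\infty$, then $\mu$ is Khintchine.*

*Proof.* We may assume $\psi\to0$. Let $N_t$ be the largest $q$ with $\psi(q)\ge2^{-t}$, or $0$ if there is none. Put $r_t=N_t2^{-td/(d+1)}$. Interchanging the sums in $\sum_t2^{-td}\sum_{q\le N_t}q^d$ shows that $\sum(q\psi(q))^d$ and $\sum r_t^{d+1}$ converge together.

*Convergence.* Let $k_t\le t$ be the largest integer with $2^{td/(d+1)-k_t}\ge N_{t+1}$. It is nonnegative for large $t$. By (16), a solution of $|x-p/q|_\infty\le\psi(q)$ with $2^{-t-1}<\psi(q)\le2^{-t}$ gives $\Lambda_t(x)\in B_{k_t}$. This event has measure $O(r_{t+1}^{d+1}+2^{-t}+\Delta_t)$, and Borel–Cantelli applies.

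*Divergence.* Let $k_t\ge0$ be the least integer with $2^{td/(d+1)+1-k_t}\le N_{t-1}$. Keep only those $t$ for which $k_t$ exists and $k_t\le t$. The discarded indices have $r_{t-1}\ll2^{-t}$. So the numbers
$$p_t=m_X(\varphi_{k_t})\asymp\min(1,r_{t-1}^{d+1})$$
have divergent sum. By mixing,
$$\int\Big(\sum_{t\le n}\varphi_{k_t}^\circ(\Lambda_t)\Big)^2d\mu\ll\sum_{s\le t\le n}\big(2^{-c(t-s)}\sqrt{p_sp_t}+\Delta_t\big)\ll1+\sum_{t\le n}p_t.$$
Chebyshev's inequality gives $\sum_t\varphi_{k_t}(\Lambda_t(x))=\infty$ almost surely.

Each positive term supplies a rational point with $q\le N_{t-1}$ and $|x-p/q|_\infty\le2^{1-t}\le\psi(q)$. Either infinitely many of these points are distinct, or $x$ is rational. In both cases $x\in W(\psi)$. ∎

### Proof of Theorem B

Taking $b=1$ in (12) gives
$$\Big|\int\varphi(\Lambda_t)\,d\mu-m_X(\varphi)\Big|\ll\mathcal S(\varphi)2^{-c_1t}$$
for some $c_1>0$. Put $\eta=c_1/(2\ell)$.

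If $t-s\le\eta t$, apply this to $\varphi(z)=\varphi_k^\circ(z)\chi(a_{s-t}z)$, whose norm is $O(2^{\ell(t-s)})$.

If $t-s>\eta t$, the second integral in (17) is exponentially small by mixing. The first is exponentially small by (12): take $b$ to be a constant multiple of the $O(2^s)$-Lipschitz function $\chi(\Lambda_s)$, and $\tau=\lfloor t\min(\eta/3,1/L)\rfloor$.

Thus $\Delta_t(\mu)\ll2^{-ct}$, and Lemma 6 applies. ∎

### Proof of Theorem A

Consider the Borel set
$$E=\Big\{\theta:\sum_tt\,\Delta_t(\mu_\theta)=\infty\Big\}.$$
By Lemma 6, it contains every exceptional translate. If $\dim_HE>0$, Frostman's lemma gives a compactly supported probability measure $\nu$ on $E$ with $\nu(B(x,r))\ll r^\beta$ for some $\beta>0$.

By the second part of Proposition 5, the preceding argument bounds the $\nu$-average of each of the $O(t^3)$ quantities (17) by $O(2^{-ct})$. Hence
$$\int\sum_tt\,\Delta_t(\mu_\theta)\,d\nu(\theta)<\infty.$$
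This contradicts $\nu(E)=1$. ∎

## 8. Proof of Theorem C

Let $\mu$ be an Ahlfors regular Gibbs measure, of exponent $s_0=\dim_HK$. By Lemma 2 it is absolutely friendly, say with decay exponent $\alpha$. The case $v=1+1/d$ is Dirichlet's theorem. Otherwise put
$$\epsilon=\frac d{d+1}-\frac1v>0,\qquad s=s_0-(d+1)\epsilon.$$
Thus $s$ is the claimed dimension. It is continuous in $v$, so it suffices to prove $\dim_H(K\cap W(v'))\le s$ for $v'>v$, and $\dim_H(K\cap W(v'))\ge s$ for $v'<v$.

Put
$$k=\lfloor\epsilon T\rfloor,\qquad M=2^{(d+1)\epsilon T},\qquad g_T=\frac{\varphi_k(\Lambda_T)}{m_X(\varphi_k)}\ll M,\qquad\nu_T=g_T\mu.$$
With $c$ as in (12), take $\tau=\lceil2(d+1)\epsilon T/c\rceil$. This is admissible for small $\epsilon$ and large $T$. We get
$$\Big|\int b\,d\nu_T-\int b\,d\mu\Big|\ll M^{-1}\qquad(|b|\le1,\ \operatorname{Lip}b\le2^{T-2\tau}).\tag{18}$$
In particular $\nu_T\to\mu$ weakly.

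**Upper bound.** Let $E_T$ be the set of points of $K$ within $2^{-T-1}$ of a rational point with denominator at most $2^{T/v}$. By (16) and (18), its $2^{-T-1}$-neighbourhood has measure $O(1/M)$. By Ahlfors regularity, $E_T$ is covered by $O(2^{sT})$ balls of radius $2^{-T}$. For $v'>v$ we have $K\cap W(v')\subset\limsup E_T$, which gives the upper bound.

**Lower bound.** We first show that
$$(\nu_T\times\nu_T)\{|x-x'|\le r\}\ll r^s\qquad(0<r\le1).\tag{19}$$
There are three ranges of $r$.

If $r\ge2^{2\tau-T}$, take a Lipschitz bump $\chi\ge1_{B(0,1)}$ and put $b(x)=\int\chi((x-x')/r)\,d\nu_T(x')$. Then
$$|b|\ll Mr^{s_0},\qquad\operatorname{Lip}b\ll Mr^{s_0-1},\qquad\int b\,d\mu\ll r^{s_0}.$$
So (18) gives $\int b\,d\nu_T\ll r^{s_0}$.

If $r\le2^{-T}$, then $\nu_T(B(x,r))\ll Mr^{s_0}\le r^s$.

Finally, let $r=2^{j-T}$ with $0\le j\le2\tau$. The support of $g_T$ lies within $O(2^{-T})$ of rational points with denominators $O(2^{Td/(d+1)-k})$. By the simplex argument of [PV, §4], those in any ball of radius $c'2^{k-T}$ lie on one hyperplane, if $c'$ is a small constant. Absolute decay gives
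$$\nu_T(B(x,r))\ll Mr^{s_0}2^{-\alpha\min(j,k)}=r^s2^{(d+1)\epsilon j-\alpha\min(j,k)}.$$
The ratio $k/\tau$ is bounded below independently of $\epsilon$, so the last exponent is nonpositive for small $\epsilon$. This proves (19).

Fix $0<s'<s$. By (19), the kernel $|x-x'|^{-s'}$ is uniformly integrable for the measures $\nu_T\times\nu_T$. Hence, for each continuous $b\ge0$, the mass and the $s'$-energy of $b\nu_T$ converge to those of $b\mu$.

We can therefore choose $T_1<T_2<\cdots$ inductively so that the measures $g_{T_1}\cdots g_{T_n}\mu$ have masses in $[1/2,2]$ and bounded $s'$-energies. Any weak limit is nonzero, has finite $s'$-energy, and is supported on $K\cap\bigcap_n\operatorname{supp}g_{T_n}$. By (16) for $B_k'$, this set lies in $W(v')$ for every $v'<v$. Letting $s'\uparrow s$ completes the proof. ∎
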